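\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\bar{\Q}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Cp}{\C_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
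\newcommand{\fn}{\mathfrak{n}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ci}{C^\infty}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\qlog}{qlog}

\begin{document}

\title{$p$-adic Differential Operators on Automorphic Forms Beyond the Ordinary Locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct $p$-adic powers of the Maass--Shimura operators over the whole locus of good reduction of a Shimura variety of Hodge type, for every prime $p$. This covers unitary groups of any signature at split, inert and ramified primes. The resulting operators interpolate the values of the $\ci$-operators at every CM point, ordinary or not. In place of $q$-expansions we use the decomposition of a form of level $p^{2a}$ under the congruence subgroup of level $p^a$. We prove that the precision of this interpolation is optimal up to a constant. We also determine the directions at a CM point in which the stronger interpolation of the ordinary theory holds at all levels; such directions exist even at supersingular points. The interpolation of values extends, with an inexplicit constant, beyond Hodge type.
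\end{abstract}

\tableofcontents

\section{Introduction}

This paper extends the $p$-adic differential operators of E.~Eischen \cite{Eis} from the ordinary locus to all Newton strata. Eischen works on $U(n,n)$, at a prime $p$ that splits in the imaginary quadratic field. Her operator $\theta$ multiplies the coefficient of $q^h$ by the entries of $h$, and at ordinary CM points it has the same values as the $\ci$-operator of H.~Maass and G.~Shimura. These two facts allow one to interpolate the derivatives of a form at such points. We remove the conditions on the prime, on the point and on the group.
\begin{enumerate}
\item On a Shimura variety of Hodge type, a form of level $p^{2a}$ is a finite sum of eigenforms for the congruence subgroup of level $p^a$, indexed by matrices $h$ of norm at most $p^{2a}$. Near any point of good reduction, the Maass--Shimura operators act on the $h$-component as multiplication by explicit linear functions of $h$, up to an operator of spectral radius at most $p^a$. This gives $p$-adic powers of all these operators (Theorem \ref{main}), and interpolation of their values at every CM point (Corollary \ref{cm}).
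\item The components to which this applies occur in a given automorphic representation if it is generic at $p$, or if it is generated by a holomorphic cusp form on $U(n,n)$ (Theorem \ref{test}).
\item In the ordinary theory the error $p^a$ can be made as small as one likes. Given a space of directions at a CM point, stable under the complex multiplication, we show that this is possible at all levels if and only if a certain subspace of the $p$-adic Lie algebra is commutative. Otherwise the error $p^a$ is optimal up to a constant factor (Theorem \ref{sharp}).
\item With an inexplicit constant in the error, the interpolation of values holds at all points of general Shimura varieties, including those of exceptional type (Theorem \ref{general}).
\end{enumerate}

\subsection{Motivation}

Many special values of $L$-functions are finite sums of Maass--Shimura derivatives at CM points, and one wants to vary the order of the derivative $p$-adically. N.~Katz \cite{Katz} did this at ordinary points for Hilbert modular forms. After \cite{Eis}, unitary groups of arbitrary signature were treated in \cite{EFMV}, and the $\mu$-ordinary locus in \cite{EM,dSG}; see \cite{LZZ} for Shimura curves.

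The closest earlier work is that of A.~Graham, P.~van Hoften and S.~Howe \cite{GHH}. They consider Shimura varieties of Hodge type at an odd prime where the group is unramified. On the $\mu$-ordinary Igusa variety they interpolate a subspace of the first order operators. When the $\mu$-ordinary locus is ordinary they obtain all the operators, and they show that the interpolation overconverges. For modular curves, overconvergence is due to F.~Andreatta and A.~Iovita \cite{AI1} and was refined in \cite{GPR}. Andreatta and Iovita \cite{AI2} used it to reach supersingular CM points whose conductor is divisible by a high enough power of $p$. For $GL_2$ and its forms, see also the work of D.~Kriz \cite{Kriz} and of Y.~Fan and X.~Wan \cite{FW}. In higher dimension we know of no earlier interpolation theorem that applies at an arbitrary CM point.

Our construction uses no Igusa tower and no canonical subgroup. The Maass--Shimura operators are commuting vector fields on a bundle of de Rham frames. We follow their flow from a point $z$ over a ball of radius about $p^{-a}$. Modulo $p^{2a}$, the monodromy of the Tate module on this ball turns out to be that of the $p$-power roots of exponentials of linear functions. A form in the $h$-component therefore behaves like $\exp(\tr h\Theta_z(X))$, for a linear map $\Theta_z$. This function is our substitute for $q^h$.

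Several ingredients come from elsewhere. We take the description by vector fields from \cite{GHH}. The map $\Theta_z$ is the geometric Sen operator of G.~Faltings \cite{Fal}, L.~Pan \cite{Pan} and J.~E.~Rodr\'iguez Camargo \cite{RC1,RC2}. The monodromy is computed with the universal cover and the quasi-logarithm of \cite{SW}. The vectors in Theorem \ref{test} are obtained by the method of F.~Rodier \cite{Rod} and of C.~M{\oe}glin and J.-L.~Waldspurger \cite{MW}. The idea of localizing vectors at the scale of the square root of the conductor is familiar from the orbit method, as in \cite{NV}.

We do not construct $p$-adic $L$-functions here. Nor do we recover the finer integral results of \cite{GHH} on the $\mu$-ordinary locus.

\subsection{Organization of the paper}

Sections \ref{forms} and \ref{symbols} contain background on automorphic forms, the Hodge--Tate map and Kummer theory. The monodromy is computed in Section \ref{expansions}. We construct the operators in Section \ref{operators} and evaluate them at CM points in Section \ref{cmsection}. Section \ref{optimal} proves optimality. Section \ref{other} treats bad reduction and Shimura varieties that are not of Hodge type; nothing before it depends on it.

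\subsection{Notation}

Fix any prime $p$, and embeddings of $\Qb$ in $\C$ and in $\Cp$. Let $\cO$ be the ring of integers of $\Cp$, let $|p|=p^{-1}$, and put $r_0=p^{-1/(p-1)}$. Fix compatible primitive roots of unity $\zeta_{p^n}\in\Qb$. They identify $\Zp(1)$ with $\Zp$ and define a character $\psi$ of $\Qp/\Zp$ by $\psi(p^{-n})=\zeta_{p^n}$. A lattice in a $p$-adic vector space defines a norm. Subspaces carry the induced norm, and duals and endomorphisms carry the operator norm.

\section{Automorphic forms and the $\ci$-differential operators}\label{forms}

In this section we recall how the Maass--Shimura operators become algebraic vector fields.

\subsection{Shimura varieties of Hodge type}

Let $(G,\mathcal X)$ be a Shimura datum with a symplectic embedding $G\subset GSp(V)$, and let $\fg=\Lie G$. The groups $GU(n,n)$ of \cite{Eis} are examples. Fix a lattice $V_\Z$ on which the symplectic form is integral, and put $L=V_\Z\otimes\Zp$. Congruences between endomorphisms of $V_{\Qp}$ refer to $\End(L)$. For $m\geq0$ let
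\[
K_m=\{g\in G(\Qp)\cap GL(L)\mid g\equiv1 \bmod p^m\}.
\]
Fix a sufficiently small tame level $K^p$, and let $M_m$ be the Shimura variety of level $K^pK_m$ over $\Qb$. It carries an abelian scheme $A$. The limit $M_\infty\to M_0$ is a $K_0$-torsor, whose points include an isomorphism $\eta:L\to T_pA$. By \cite[(2.1.2), (2.3.3)]{Kis}, $M_0$ is a closed subvariety of the generic fiber of a moduli scheme of polarized abelian varieties with prime-to-$p$ level structure. We call this scheme the Siegel scheme.

\subsection{The Gauss--Manin connection and frames}

Let $H$ be the de Rham homology of $A$, with Gauss--Manin connection $\nabla$ and Hodge filtration $\Fil\subset H$. Thus $H/\Fil=\Lie A$. Fix a Hodge cocharacter $\mu$ of $G_{\Qb}$, with weight decomposition $V_{\Qb}=V_0\oplus V_1$, where $V_1$ corresponds to $\Lie A$. Let $\varepsilon$ be the projector onto $V_1$, and let
\[
\fp=\fg_{\Qb}\cap\Hom(V_0,V_1).
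\]
We use the same letter after extension of scalars. The product of any two elements of $\fp$ is zero.

A \emph{frame} is an isomorphism $\beta:V\otimes\cO_M\to H$ that takes $V_0$ to $\Fil$ and takes the tensors defining $G$ to their de Rham realizations. Let $\cP_m\to M_m$ be the bundle of frames. The $\fg$-valued one-form $\beta^{-1}\nabla\beta$ trivializes the tangent bundle of $\cP_m$, by the Kodaira--Spencer isomorphism. Hence each $X\in\fg$ defines a vector field $\theta_X$ with
\[
\nabla_{\theta_X}\beta=\beta X.
\]
Since $\nabla$ is flat, $X\mapsto\theta_X$ respects brackets; see \cite[\S1.2]{GHH}. In particular the $\theta_X$ with $X\in\fp$ commute. A polynomial $P$ on $\fp^\vee$ thus defines an operator $P(\theta)$.

Let $\cN_m$ be the ring of regular functions on $\cP_m$ over $\Cp$, and let $\cN_\infty=\bigcup\cN_m$. We call its elements \emph{forms}; they are the nearly holomorphic automorphic forms of all weights. A holomorphic form of weight $\rho$ is a vector-valued function on $\cP_m$, and we treat it one coordinate at a time. Since $\det\Fil$ is ample, $\cN_m$ separates the points of each fiber of $\cP_m\to\cP_0$.

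The group $G(\Qp)$ acts on $\cP_\infty$ on the right, by quasi-isogenies, and on forms by $(gf)(z)=f(zg)$. This action commutes with the $\theta_X$. It is free on $\cP_\infty(\Cp)$, because a self-quasi-isogeny that fixes a frame is the identity.

\subsection{Comparison with the operators of Shimura and Eischen}

The operators of \cite[\S\S8--9]{Eis} start from a splitting $H=\Fil\oplus\,U$ with $U$ horizontal. This is the Hodge splitting in the $\ci$ case (where one differentiates in holomorphic directions), and the unit root splitting in the $p$-adic case. One applies the connection induced on $\Fil\oplus H/\Fil$, followed by the Kodaira--Spencer isomorphism. In the $\ci$ case this gives Shimura's operators $D_\rho$ \cite{Shi,Har}. Call a frame \emph{adapted} if $\beta(V_1)=U$. The following is well known.

\begin{lem}\label{compare}
In an adapted frame, the $d$-th iterate of either operator applied to a holomorphic form $f$ is the multilinear map $(X_1,\dots,X_d)\mapsto\theta_{X_1}\cdots\theta_{X_d}f$ on $\fp$.
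\end{lem}

\begin{proof}
Let $\beta$ be a local family of adapted frames. As $U$ is horizontal, $\beta^{-1}\nabla\beta=\omega_0+\omega_1$, where $\omega_0$ commutes with $\mu$ and $\omega_1$ has values in $\fp$. Here $\omega_0$ is the induced connection and $\omega_1$ is the Kodaira--Spencer isomorphism. Let $f$ be any function on $\cP_m$ that is equivariant for the centralizer of $\mu$. Its covariant derivative is $d(f\circ\beta)-(\theta_{\omega_0}f)\circ\beta=(\theta_{\omega_1}f)\circ\beta$. The function $X\mapsto\theta_Xf$ is again equivariant, so we may iterate.
\end{proof}

\section{The Hodge--Tate map and Kummer theory}\label{symbols}

In this section we define the two objects in terms of which the monodromy will be expressed.

\subsection{The map $\Theta_z$}

Let $\cG$ be a $p$-divisible group over a $p$-adically complete $\cO$-algebra $S$. Let $E\cG$ be its universal vector extension. The vector subgroup of $E\cG$ is the Hodge filtration $\Fil$, the kernel of $\pr:\Lie E\cG\to\Lie\cG$. Put $\cG(S)=\varprojlim\cG(S/p^n)$, and let $\tilde\cG(S)$ be the group of sequences $y=(y_0,y_1,\dots)$ in $\cG(S)$ with $py_{n+1}=y_n$. We use the following facts from \cite[\S\S3.1--3.2]{SW}. For $\varpi\in\cO$ with $0<|\varpi|<1$, reduction is a bijection $\tilde\cG(S)\to\tilde\cG(S/\varpi)$. There is a homomorphism
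\[
s:\tilde\cG(S)\to E\cG(S),\qquad s(y)=\lim p^n\hat y_n,
\]
where $\hat y_n$ is any lift of $y_n$. Its restriction to the Tate module is the Hodge--Tate map $\alpha:T_p\cG\to\Fil$, whose sign we fix by this formula.

Suppose that $S=\cO$. The group $\Hom(\cG,\mu_{p^\infty})$ is dual to $T_p\cG$. Define $j:\Lie\cG\to T_p\cG\otimes\cO$ by $\langle\chi,j\lambda\rangle=d\chi(\lambda)$. Up to sign, this is the transpose of the Hodge--Tate map of the dual group. The cokernel of $\alpha\otimes1:T_p\cG\otimes\cO\to\Fil$ is killed by $p^\gamma$, where $\gamma=1/(p-1)$ for odd $p$ and $\gamma=2$ for $p=2$ (\cite[Chapter II]{Far}, \cite[\S1]{PS}).

Let $z=(A,\beta,\eta)\in\cP_\infty(\Cp)$ have \emph{good reduction}, so that $A$ extends to an abelian scheme $\cA$ over $\cO$. Let $\Lambda_z\subset V_{\Cp}$ be the inverse image under $\beta$ of the de Rham homology of $\cA$. Let $\|\cdot\|_z$ be the corresponding norm. For $X\in\fp$ put
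\[
\Theta_z(X)=\eta^{-1}\circ j\circ\pr\circ\,\beta X\beta^{-1}\circ\alpha\circ\eta\ \in\ \End(L)\otimes\Cp .
\]
The norm of $\Theta_z(X)$ is always taken with respect to $L$. By functoriality,
\begin{equation}\label{equiv}
\Theta_{zg}(X)=g^{-1}\Theta_z(X)g\qquad(g\in G(\Qp)).
\end{equation}

\begin{lem}\label{norms}
We have $\|\Theta_z(X)\|\leq\|X\|_z\leq p^{2\gamma}\|\varepsilon\|_z^2\,\|\Theta_z(X)\|$. In particular $\Theta_z$ is injective.
\end{lem}

\begin{proof}
Let $\bar X:\Fil\to\Lie A$ be induced by $X$. The integrality of $\alpha$ and $j$, and the bound on cokernels, give $\|\Theta_z(X)\|\leq\|\bar X\|\leq p^{2\gamma}\|\Theta_z(X)\|$. Clearly $\|\bar X\|\leq\|X\|_z$. Finally, $X$ is the composite of $1-\varepsilon$, of $\bar X$, and of the section of $\pr$ induced by $\varepsilon$.
\end{proof}

\subsection{Kummer theory on a ball}

By a \emph{ball} $B$ we mean a finite free $\cO$-lattice in a $\Cp$-vector space, regarded as a closed polydisc. Let $R$ be its ring of functions of norm at most $1$. Fix a universal pro-(finite \'etale) cover $\tilde B$, with a point $\tilde0$ over the origin and with group $\pi_1(B)$. Let $\bar R$ be the integral closure of $R$ in the union of the rings of the finite covers. Elements of $\bar R[1/p]$ are determined by their Taylor series at $\tilde0$.

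Let $g$ be an analytic function on $B$ with $g(0)=0$. For large $n$, the series $\exp(p^ng)$ is a unit of $R$. Let $\e(g)\in\bar R^\times$ be its $p^n$-th root with value $1$ at $\tilde0$. The Taylor series of $\e(g)$ is $\exp(g)$. There is a unique continuous homomorphism $\kappa[g]:\pi_1(B)\to\Qp$ with
\[
\sigma(\e(xg))=\psi\bigl(x\,\kappa[g](\sigma)\bigr)\,\e(xg)\qquad\text{for all }x\in\Qp .
\]
It is $\Qp$-linear in $g$. If $W$ is a $\Qp$-vector space and $g$ has values in $W\otimes\Cp$, we define $\kappa[g]:\pi_1(B)\to W$ coordinatewise.

\begin{lem}\label{kummer}
Let $B$ be a ball.
\begin{enumerate}
\item If $\sup_B|g|<r_0$, then $\kappa[g]$ has values in $\Zp$. For linear $g$ the converse holds.
\item Every continuous homomorphism $\pi_1(B)\to\Z/p^n$ is the reduction of $\kappa[\log u]$, for a unit $u$ with $u(0)=1$ and $\sup_B|u-1|<1$.
\item Let $0<|\lambda|<1$. Every continuous homomorphism $c:\pi_1(B)\to\Qp$ restricts to $\kappa[g]$ on $\pi_1(\lambda B)$, for a unique $g$.
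\end{enumerate}
\end{lem}

\begin{proof}
The map $\kappa[g]$ has values in $\Zp$ exactly when the series $\exp(g)$ converges on $B$. This gives (1). Part (2) is Kummer theory, since $\mathrm{Pic}(B)=0$. The unit $u$ is unique up to $p^n$-th powers.

For (3) we may assume that $c$ has values in $\Zp$. Choose $u_n$ as in (2) for $c\bmod p^n$. The logarithms of all units on $B$ with value $1$ at $0$ are uniformly bounded on $\lambda B$. So $\log u_n$ converges there to some $g$, and $c=\kappa[g]$ by (1). If $\kappa[g]=0$, then $\exp(p^{-n}g)$ is analytic of norm $1$ for all $n$. Looking at the term of lowest degree gives $g=0$.
\end{proof}

\section{Expansions at a point of good reduction}\label{expansions}

In this section we obtain our substitute for $q$-expansions.

\subsection{Monodromy along the flow}

Let $z\in\cP_\infty(\Cp)$, and let $B$ be a ball in a subspace of $\fp$. A \emph{flow} of $z$ over $B$ is a map $\Phi:\tilde B\to\cP_\infty$, that is, a point of $\cP_\infty(\bar R[1/p])$, with the following properties. It sends $\tilde0$ to $z$. It carries each constant vector field $\partial_X$ to $\theta_X$. Finally, $\sigma\Phi=\Phi k_\sigma$ for a continuous homomorphism $k:\pi_1(B)\to G(\Qp)$, the \emph{monodromy}. The Taylor series of $f\circ\Phi$ is then
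\begin{equation}\label{taylor}
\sum_{n\geq0}\frac{(\theta_X^nf)(z)}{n!}.
\end{equation}
In particular $\Phi$ and $k$ are unique if they exist, and they are compatible with shrinking $B$.

\begin{prop}\label{key}
Let $z$ have good reduction, let $a\geq0$ be an integer, and suppose that $\sup_{X\in B}\|X\|_z<p^{-a}r_0$. Then $z$ has a flow over $B$. Every point $z'$ of its image has good reduction, with $\Lambda_{z'}=\Lambda_z$. The monodromy takes values in $K_a$, and
\begin{equation}\label{mono}
k_\sigma\equiv1+\kappa[\Theta_z](\sigma)\pmod{p^{2a}}.
\end{equation}
\end{prop}

\begin{proof}
Put $\cG=\cA[p^\infty]$. Identify $T_p\cG$ with $L$ by $\eta$, and $\Lie E\cG$ with $\Lambda=\Lambda_z$ by $\beta$. Write $X$ for the universal point of $B$. Choose $\varpi\in\cO$ with $0<|\varpi|<r_0$ and $X\in p^a\varpi\End(\Lambda)\otimes R$.

\emph{Construction of the flow.} The ideal $p^a\varpi R$ has topologically nilpotent divided powers. By Grothendieck--Messing theory \cite[Chapter V]{Mes}, the constant abelian scheme over $R/p^a\varpi$ has a formal lift $\cA'$ to $R$ with de Rham homology $\Lambda\otimes R$ and Hodge filtration $(1+X)\Fil$. The elements of $\Lambda$ are horizontal \cite{MM}. The polarization lifts because $1+X$ is symplectic, and the tame level structure lifts uniquely. We obtain an $R$-point of the Siegel scheme, and $1+X$ is a symplectic frame on it. For $Y$ tangent to $B$ we have
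\[
\nabla_{\partial_Y}(1+X)=Y=(1+X)Y.
\]
So the resulting map from $B$ to the Siegel frame bundle carries $\partial_Y$ to $\theta_Y$. These vector fields are tangent to the closed subvariety $\cP_0$, which contains the image of the origin. Hence the map factors through $\cP_0$, first formally and then on $B$. Lifting it to the $K_0$-torsor $\cP_\infty$ gives $\Phi$ and $k$. The assertion about lattices holds because $1+X$ is an automorphism of $\Lambda\otimes R$.

\emph{A filtration of the universal cover.} Let $S$ be the $p$-adic completion of $\bar R$. The ring $S[1/p]$ has no nontrivial idempotent, since a close approximation to one would disconnect a finite connected cover of $B$. So all points of $\cG[p^n](S)$ are constant. The exponential identifies $\varpi S\otimes\Lie\cG$ with the kernel of $\cG(S)\to\cG(S/\varpi)$, and likewise for $E\cG$ \cite[Chapter III]{Mes}. In particular this kernel is torsion-free. Put
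\[
W_n=\{y\in\tilde\cG(S)\mid y_n\equiv0\bmod\varpi\}.
\]
Then $W_n=p^nW_0$ is stable under $\pi_1(B)$, and $L\cap W_n=p^nL$. We shall use the following implication:
\begin{equation}\label{divide}
y(\tilde0)=0\ \text{ and }\ y_0\in\exp(p^n\varpi S\otimes\Lie\cG)\quad\Longrightarrow\quad y\in W_n .
\end{equation}
Indeed, if $y_0=\exp\lambda$, then $y_n-\exp(p^{-n}\lambda)$ is a point of $\cG[p^n](S)$ that vanishes at $\tilde0$, hence is zero.

Let $y\in W_0$, with $y_0=\exp\lambda$. Lift $\lambda$ to $\hat\lambda\in\varpi S\otimes\Lambda$. Then $s(y)=\exp\hat\lambda+w$ with $w\in S\otimes\Fil$. For large $n$,
\[
\qlog(y):=p^{-n}\log(p^ns(y))=\hat\lambda+w.
\]
Thus $\qlog:W_0\to S\otimes\Lambda$ is additive, restricts to $\alpha$ on $L$, and satisfies $\pr\qlog(y)=\lambda$.

\emph{The deformed Tate module.} Put $\cG'=\cA'[p^\infty]$. For $t\in L$, let $y'_t$ be the section of $T_p\cG'$ over $\bar R$ with value $t$ at $\tilde0$. Let $y_t\in\tilde\cG(S)$ be the element with the same reduction modulo $p^a\varpi$. Then $y_t(\tilde0)=t$, and by the definition of $k$,
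\begin{equation}\label{galois}
\sigma y_t=y_{k_\sigma t}.
\end{equation}
The zeroth component of $y_t$ is $\exp\lambda_t$ with $\lambda_t\in p^a\varpi S\otimes\Lie\cG$. By \eqref{divide}, $y_t-t\in W_a$. Therefore $\qlog(y_t)\equiv\alpha(t)\bmod p^a$. Also, \eqref{galois} modulo $W_a$ gives $k_\sigma\in K_a$.

The identification of $\Lie E\cG'$ with $\Lambda\otimes R$ comes from an isomorphism $E\cG'\cong(E\cG)_R$ that is the identity modulo $p^a\varpi$ \cite[Theorem IV.2.2]{Mes}. By the formula defining $s$, it takes $s(y'_t)$ to $s(y_t)$. Since $s(y_t')$ lies in the vector subgroup of $E\cG'$, we find $\qlog(y_t)\in(1+X)(S\otimes\Fil)$. Apply $\pr\circ(1-X)$. This gives
\[
\lambda_t=\pr(X\qlog(y_t))\equiv\ell_t\pmod{p^{2a}\varpi},\qquad\text{where }\ell_t=\pr(X\alpha(t)).
\]
Let $v_t\in\tilde\cG(S)$ be the system of $p$-power division points of $\exp\ell_t\in\cG(R)$ that vanishes at $\tilde0$. It is additive in $t$. By \eqref{divide},
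\[
v_t\in W_a,\qquad y_t-t-v_t\in W_{2a}.
\]
Since $k_\sigma t-t\in p^aL$, we have $v_{k_\sigma t}-v_t\in W_{2a}$. So \eqref{galois} modulo $W_{2a}$ reads
\[
k_\sigma t-t\equiv\sigma v_t-v_t.
\]
Both sides lie in $L$, so this is a congruence modulo $p^{2a}L$.

Finally, let $\chi\in\Hom(\cG,\mu_{p^\infty})$. Then $\chi(v_t)$ is the system of $p$-power roots of $\exp(d\chi(\ell_t))=\exp\langle\chi,\Theta_z(X)t\rangle$ with value $1$ at $\tilde0$. Hence $\sigma v_t-v_t=\kappa[\Theta_z](\sigma)\,t$, which proves \eqref{mono}.
\end{proof}

\subsection{Forms of type $(a,h)$}

For $h\in p^{-2a}\End(L)$, the formula $\psi_h(k)=\psi(\tr h(k-1))$ defines a character of $K_a/K_{2a}$.

\begin{defi}
A form $f$ has \emph{type} $(a,h)$ if $kf=\psi_h(k)f$ for all $k\in K_a$. For $z$ of good reduction, define $\xi_z=\xi_z(h)\in\fp^\vee$ to be the linear form $X\mapsto\tr(h\Theta_z(X))$.
\end{defi}

Suppose that $a\leq m\leq2a$. Then $k\mapsto k-1$ embeds $K_a/K_m$ in the additive group $p^a\End(L)/p^m\End(L)$. So \emph{every} form in $\cN_m$ is a finite sum of forms of type $(a,h)$ with $h\in p^{-m}\End(L)$. The summands are linear combinations of translates of the form, so they are holomorphic if it is. Conversely, since forms separate the points of a fiber, every type contains a form with value $1$ at any given point.

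\begin{cor}\label{expansion}
In the situation of Proposition \ref{key}, let $f$ have type $(a,h)$. Then $f\circ\Phi=\e(\xi_z)F$ with $F$ analytic on $B$.
\end{cor}

\begin{proof}
An element $\sigma$ multiplies $f\circ\Phi$ by $\psi_h(k_\sigma)$. By \eqref{mono},
\begin{equation}\label{chars}
\psi_h(k_\sigma)=\psi(\kappa[\xi_z](\sigma)).
\end{equation}
Hence $\e(-\xi_z)\,f\circ\Phi$ is invariant under $\pi_1(B)$.
\end{proof}

\section{The $p$-adic differential operators}\label{operators}

In this section we define spaces of $p$-adic automorphic forms and construct $p$-adic powers of differential operators on them.

\subsection{$p$-adic automorphic forms}

Fix a lattice $\Lambda\subset V_{\Cp}$, and use its norms on $\fp$ and $\fp^\vee$. Fix a type $(a,h)$ and $\xi\in\fp^\vee$. Let $\cU$ be the set of $z\in\cP_\infty(\Cp)$ of good reduction with
\[
\Lambda_z=\Lambda\qquad\text{and}\qquad\|\xi_z-\xi\|\leq p^a.
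\]
As $\Lambda$ and $\xi$ vary, these sets cover the locus of good reduction.

Every form is bounded on $\cU$. Indeed, $\cN_m$ is integral over $\cN_0$. The variety $\cP_0$ is closed in the generic fiber of the scheme $\mathrm{Isom}(\Lambda,H)$ over the Siegel scheme. This scheme is of finite type over $\cO$, and $\cU$ maps to its $\cO$-points.

\begin{defi}
The space $\cV=\cV(\Lambda,a,h,\xi)$ of \emph{$p$-adic automorphic forms} is the closure of the forms of type $(a,h)$ in the Banach space of bounded functions on $\cU$.
\end{defi}

\subsection{$p$-adic powers}

Let $X_1,\dots,X_d$ be an orthonormal basis of $\fp$. We consider the following condition on a polynomial $P$ on $\fp^\vee$:
\begin{equation}
P\text{ has no zero in the closed ball of radius }p^a\text{ about }\xi.\tag{$\star$}
\end{equation}

\begin{thm}\label{main}
The vector fields $\theta_X$, for $X\in\fp$, induce commuting bounded operators on $\cV$, with the following properties.
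\begin{enumerate}
\item For all $n_1,\dots,n_d\geq0$,
\[
\Bigl\|\prod_i(\theta_{X_i}-\xi(X_i))^{n_i}\Bigr\|\leq\prod_i|n_i!|\,(p^a/r_0)^{n_i}\leq\prod_i(n_i+1)\,p^{an_i}.
\]
\item For each $\varrho>p^a$, the map $P\mapsto P(\theta)$ extends to a continuous action on $\cV$ of the algebra of analytic functions on the closed ball of radius $\varrho$ about $\xi$. If $\varrho\geq p^a/r_0$, this action does not increase norms.
\item If $P$ satisfies $(\star)$, there is a locally analytic homomorphism $x\mapsto\langle P(\theta)\rangle^x$ from $\Zp$ to the automorphisms of $\cV$ such that
\[
\langle P(\theta)\rangle^n=P(\xi)^{-n}P(\theta)^n\qquad\text{for all integers }n\geq0.
\]
\item If moreover $|P/P(\xi)-1|\leq p^{-b}$ on the ball of radius $p^a/r_0$, with $b\geq1$, then
\[
\|\langle P(\theta)\rangle^x-\langle P(\theta)\rangle^{x'}\|\leq p^{-b}|x-x'|.
\]
\end{enumerate}
\end{thm}

\begin{proof}
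Let $z\in\cU$. Let $B=\{\|X\|\leq r\}$, with $r\in p^\Q$ and $r<p^{-a}r_0$, and let $\Phi$ be the flow of $z$ over $B$.

We first check that the image of $\Phi$ lies in $\cU$. Let $z'$ be the value of $\Phi$ at a point of $\tilde B$. Moving the origin to that point exhibits $\Phi$ as the flow of $z'$, with the same monodromy. For linear $g$, the homomorphism $\kappa[g]$ does not depend on the origin. So \eqref{chars}, applied to $z$ and to $z'$, shows that $\kappa[\xi_z-\xi_{z'}]$ has values in $\Zp$. By Lemma \ref{kummer}(1), $\|\xi_z-\xi_{z'}\|<r_0/r$. The point $z'$ stays in the image as $r$ increases to $p^{-a}r_0$. Hence $\|\xi_z-\xi_{z'}\|\leq p^a$, and $z'\in\cU$.

Let $f$ have type $(a,h)$. The function $\e(\xi_z-\xi)$ is analytic on $B$. By Corollary \ref{expansion}, so is $\e(-\xi)\,f\circ\Phi$, and its norm is at most $\sup_\cU|f|$. Its partial derivatives at the origin are the numbers $\bigl(\prod_i(\theta_{X_i}-\xi(X_i))^{n_i}f\bigr)(z)$. Apply Cauchy's inequalities and let $r$ tend to $p^{-a}r_0$. This gives the first inequality of (1). It also shows that the $\theta_X$, which preserve types, pass to $\cV$. The second inequality of (1) holds because $|n!|\,r_0^{-n}=p^{\Sigma(n)/(p-1)}\leq n+1$, where $\Sigma(n)$ is the sum of the base $p$ digits of $n$.

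Part (2) follows from (1) by substituting $\theta-\xi$ in power series.

If $P$ satisfies $(\star)$, it is a unit on the ball of radius $p^a$. So $\varphi=P/P(\xi)-1$ has norm less than $1$ there, and hence also on a ball of some radius $\varrho>p^a$. In the algebra of that ball, $x\mapsto(1+\varphi)^x=\sum_i\binom xi\varphi^i$ is a locally analytic homomorphism on $\Zp$. Applying (2) gives (3). Under the hypothesis of (4), $(1+\varphi)^x-(1+\varphi)^{x'}$ has norm at most $p^{-b}|x-x'|$ on the ball of radius $p^a/r_0$, so (4) also follows from (2).
\end{proof}

\begin{rmk}
Take $a=0$, $h=0$ and $\xi=0$. Then $\cU$ consists of all points of good reduction with lattice $\Lambda$. By Lemma \ref{compare}, the operators $\theta_X$ restrict to those of \cite{Eis} at ordinary points with unit root frames. In general, (1) is the part of the formula $\theta q^h=hq^h$ that survives off the ordinary locus. Keeping only the components of a form for which $(\star)$ holds is the analogue of $p$-depletion.
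\end{rmk}

We next show that $(\star)$ holds for most types. We say that it holds \emph{at $z$} if it holds with $\Lambda=\Lambda_z$ and $\xi=\xi_z(h)$.

\begin{prop}\label{most}
Let $z$ have good reduction.
\begin{enumerate}
\item Let $P\neq0$ have homogeneous part of top degree $P^\circ$. Then $P_z(Y)=P^\circ(\xi_z(Y))$ is a nonzero polynomial function of $Y\in\End(L)$. There is $c>0$, independent of $a$, such that $(\star)$ holds at $z$ for the type $(a,p^{-2a}Y)$ whenever $|P_z(Y)|>cp^{-a}$. In particular, the proportion of $h\in p^{-2a}\End(L)$ for which $(\star)$ holds tends to $1$ as $a\to\infty$.
\item If $p\geq5$ and $\|\varepsilon\|_z=1$, then every nonzero $X\in\fp$, viewed as a linear polynomial, satisfies $(\star)$ at $z$ for some type $(1,h)$. Thus level $p^2$ suffices.
\end{enumerate}
\end{prop}

\begin{proof}
Over $\Cp$, the map $Y\mapsto\xi_z(Y)$ is the transpose of the injective map $\Theta_z$. So it is surjective, and $P_z\neq0$. If $\|\xi'-\xi_z(p^{-2a}Y)\|\leq p^a$, then $\|p^{2a}\xi'-\xi_z(Y)\|\leq p^{-a}$. Since $\|\xi_z(Y)\|\leq1$, it follows that $|p^{2a\deg P}P(\xi')-P_z(Y)|\leq cp^{-a}$. This proves (1), as the zero set of $P_z$ has measure zero.

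For (2), choose $h\in p^{-2}\End(L)$ with $|\xi_z(X)|=p^2\|\Theta_z(X)\|$. By Lemma \ref{norms} this is at least $p^{2-2/(p-1)}\|X\|_z$, which exceeds $p\|X\|_z$.
\end{proof}

\section{Values at CM points}\label{cmsection}

In this section we compare the $p$-adic and $\ci$-operators at CM points, and we find suitable forms inside a given representation.

\subsection{Interpolation}

Let $A$ be a point of $M_0(\Qb)$ whose Mumford--Tate group $T$ is a torus. Let $E\subset\End(A)\otimes\Q$ be the commutative algebra spanned by $T(\Q)$, and let $\mu_A$ be the Hodge cocharacter of $T$. The Hodge splitting is the weight decomposition of $\mu_A$, so its projector lies in $E\otimes\Qb$. Hence there are frames over $\Qb$ adapted to it. By a \emph{CM point} we mean a point $z\in\cP_\infty(\Qb)$ over such an $A$, with such a frame. It has good reduction over $\Cp$. We impose no condition on the reduction, or on the behavior of $p$ in $E$.

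Let $f$ be a holomorphic form over $\Qb$, and let $P$ be a polynomial over $\Qb$. Write $P(D)f(z)$ for the value, in the frame of $z$, of the $\ci$-operator defined by $P$. By Lemma \ref{compare} it equals $P(\theta)f(z)$, so it is algebraic. Theorem \ref{main} now gives the following.

\begin{cor}\label{cm}
Let $z$ be any CM point. Let $f$ be a holomorphic form over $\Qb$, of any weight and of type $(a,h)$. Suppose that the polynomials $P_1,\dots,P_r$ over $\Qb$ satisfy $(\star)$ at $z$. Then
\[
(n_1,\dots,n_r)\longmapsto\frac{(P_1^{n_1}\cdots P_r^{n_r})(D)f(z)}{P_1(\xi_z)^{n_1}\cdots P_r(\xi_z)^{n_r}}
\]
extends to a locally analytic function on $\Zp^r$, namely $\bigl(\prod_i\langle P_i(\theta)\rangle^{x_i}f\bigr)(z)$.
\end{cor}

The denominators are the $p$-adic periods. They are polynomials in Hodge--Tate periods of $A$ and its dual, and they need not be units.

\subsection{Forms in a given representation}

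Through $\eta$, the torus $T_{\Qp}$ lies in $G_{\Qp}$, and $\mu_A$ is conjugate to $\mu$. Through $\beta$, the torus $T$ acts on $\fp$, and $\mu_A$ acts there with weight $1$. Both actions come from $E$, so $\Theta_z$ is $T$-equivariant.

\begin{lem}\label{image}
At a CM point, $\Theta_z(\fp)$ is the subspace of $\fg_{\Cp}$ of weight $1$ for $\mu_A$.
\end{lem}

\begin{proof}
Let $B_a=\{\|X\|_z\leq p^{-a-2}\}$. For $a\geq2$, Proposition \ref{key} gives
\begin{equation}\label{logk}
\log k_\sigma\equiv\kappa[\Theta_z](\sigma)\pmod{p^{2a-1}}\qquad(\sigma\in\pi_1(B_a)).
\end{equation}
Let $\ell:\End(L)\to\Zp$ be a linear form that vanishes on $\fg$. Then $\kappa[\ell\Theta_z]$ is divisible by $p^{2a-1}$ on $\pi_1(B_a)$. Lemma \ref{kummer}(1) gives $\|\ell\Theta_z\|<p^{3-a}$ for all $a$, so $\ell\Theta_z=0$. Thus $\Theta_z(\fp)\subset\fg_{\Cp}$. Equivariance, injectivity and a count of dimensions finish the proof.
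\end{proof}

\begin{thm}\label{test}
Let $\pi$ be the representation of $G(\Qp)$ generated by a holomorphic form over $\Qb$. Assume one of the following.
\begin{enumerate}
\item The group $G_{\Qp}$ is quasi-split, and $\pi$ has a nonzero Whittaker functional.
\item We have $G=GU(n,n)$ for an imaginary quadratic field, and the form has a nonzero Fourier coefficient of rank $n$. This holds for every nonzero cusp form.
\end{enumerate}
Then, for every CM point $z$ and all nonzero polynomials $P_1,\dots,P_r$, there is a nonzero $f\in\pi$ of a type for which $P_1,\dots,P_r$ satisfy $(\star)$ at $z$.
\end{thm}

\begin{proof}
It suffices to treat $P=P_1\cdots P_r$. In case (1), let $\nu$ be the sum of the positive coroots and put $w=2$. In case (2), let $\nu$ be a cocharacter of $G_{\Qp}$ with weights $0,\pm1$ on $\fg$ that defines the Siegel parabolic of the cusp, and put $w=1$. Let $N$ and $Q$ be the connected subgroups whose Lie algebras are the parts of $\fg$ of $\nu$-weight $>0$ and $\leq0$. By hypothesis there are $Y\in\fg_{\Qp}$ of weight $-w$, a $\Qb$-linear map $\ell:\pi\to\C$ and $f_0\in\pi$ with $\ell(f_0)\neq0$ and
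\[
\ell(uf)=\psi(\tr(Y\log u))\,\ell(f)\qquad(u\in N(\Qp),\ f\in\pi).
\]
In case (1), $Y$ is regular nilpotent. In case (2), it has rank $n$. In both cases, the closure of the geometric orbit of $Y$ contains the subspace of $\fg_{\Cp}$ of weight $-1$ for $\mu_A$. By Lemma \ref{image}, $Y'\mapsto\xi_z(Y')$ maps this subspace onto $\fp^\vee$. Since $K_0$ is Zariski dense in $G$, there is $g\in K_0$ with $P_z(gYg^{-1})\neq0$.

Multiplication $N\times Q\to G$ is an open immersion. So there is an integer $c\geq1$, with $p^cY\in\End(L)$, such that for large $a$ each $k\in K_a$ factors as $k=uq$ with $u\in N\cap K_{a-c}$ and $q\in Q\cap K_{a-c}$. Then
\[
k-1\equiv\log u+(q-1)\pmod{p^{2a-3c}}.
\]
For large $i$, put $a=\lceil wi/2\rceil+2c$, $h=p^{-wi}Y$ and $t=\nu(p)^i$. As $q-1$ has weights $\leq0$, we have $\tr h(q-1)=0$. Hence $\psi_h(k)=\psi(\tr(h\log u))$. For the same reason $t^{-1}qt$ tends uniformly to $1$ as $i\to\infty$, so it fixes $f_0$ for large $i$. Therefore
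\[
\ell(t^{-1}ktf_0)=\ell(t^{-1}utf_0)=\psi_h(k)\,\ell(f_0).
\]
Let $f_1$ be the average of $\psi_h(k)^{-1}ktf_0$ over $k\in K_a$. It has type $(a,h)$, and $\ell(t^{-1}f_1)=\ell(f_0)\neq0$. The form $f=gf_1$ has type $(a,ghg^{-1})$. Since $2a-wi$ is bounded, Proposition \ref{most}(1) shows that $(\star)$ holds for large $i$.
\end{proof}

For $U(n,n)$ one may take for $P_1,\dots,P_n$ the leading principal minors on $\fp^\vee\cong M_n$. Their monomials are the highest weight vectors of $\mathrm{Sym}(\fp)$. So, for a suitable vector in the representation generated by any cusp form, the highest weight components of Shimura's operators $D_\rho^Z$ vary in an $n$-variable $p$-adic family. This holds at any given CM point and for any prime.

\section{Optimality}\label{optimal}

At ordinary points, the derivatives of a form are the moments of a measure, so one can integrate functions that are analytic only on very small balls. In this section we determine how small the balls can be in general.

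\begin{defi}
Let $z$ have good reduction, and let $\fs\subset\fp_{\Cp}$ be a subspace. Let $\varrho_m(z,\fs)$ be the infimum of the $\varrho>0$ with the following property. For every $f\in\cN_m$, the restriction of \eqref{taylor} to $\fs$ is a finite sum of series $\exp(\xi(X))F(X)$, where $\xi\in\fs^\vee$ and $F$ converges for $\|X\|_z<r_0/\varrho$.
\end{defi}

As in Theorem \ref{main}, such a decomposition extends $P\mapsto P(\theta)f(z)$ to the functions that are analytic on the balls of any radius greater than $\varrho$ about the exponents $\xi$. If the derivatives of every $f\in\cN_m$ are the moments of a measure on a compact subset of $\fs^\vee$, then $\varrho_m=0$.

\begin{thm}\label{sharp}
Let $\fh$ be the smallest $\Qp$-subspace of $\End(V_{\Qp})$ with $\Theta_z(\fs)\subset\fh\otimes\Cp$.
\begin{enumerate}
\item If $\fh$ is not commutative, there is $c>0$ such that for all large $m$,
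\[
c\,p^{m/2}\leq\varrho_m(z,\fs)\leq p^{\lceil m/2\rceil}.
\]
\item Suppose that $z$ is a CM point, that $\fs$ is stable under $T$, and that $\fh$ is commutative. Then $\varrho_m(z,\fs)=0$ for every $m\geq0$. The exponents can be taken in the compact group $\{h\circ\Theta_z\mid h\in\Hom(\fh_m,\Zp)\}$, where $\fh_m$ is the lattice of $Y\in\fh$ with $\exp Y\in K_m$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (1)]
The upper bound is Corollary \ref{expansion}, with $a=\lceil m/2\rceil$. For the lower bound, let $B_a=\{X\in\fs\mid\|X\|_z\leq p^{-a-2}\}$, and let $\Gamma_a\subset\fh$ be the image of $\pi_1(B_a)$ under $\kappa[\Theta_z]$. By the minimality of $\fh$, the function $\ell\mapsto\|\ell\Theta_z|_\fs\|$ is a norm on $\fh^\vee$. If $\ell(\Gamma_a)\subset\Zp$, this norm is less than $p^{a+2}$, by Lemma \ref{kummer}(1). By duality, $\Gamma_a$ contains $p^{a+c_1}(\fh\cap\End L)$, for an integer $c_1\geq0$ independent of $a$.

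Choose $Y,Y'\in\fh\cap\End(L)$ with $[Y,Y']\neq0$. Let $\sigma,\sigma'\in\pi_1(B_a)$ map to $p^{a+c_1}Y$ and $p^{a+c_1}Y'$. By \eqref{mono},
\[
k_\sigma k_{\sigma'}-k_{\sigma'}k_\sigma\equiv p^{2a+2c_1}[Y,Y']\pmod{p^{3a}}.
\]
So there is $c_2$ such that, for all large $a$, the commutator of $k_\sigma$ and $k_{\sigma'}$ does not lie in $K_{2a+c_2}$.

Suppose that $\varrho_m<p^a$, and let $\Phi$ be the flow over $B_a$. For $f\in\cN_m$, comparison of Taylor series shows that $f\circ\Phi$ is a sum of terms $\e(\xi)F$ with $F$ analytic on $B_a$. Hence it is fixed by commutators in $\pi_1(B_a)$. Evaluate at $\tilde0$. Since $\cN_m$ separates the points of a fiber, the commutator of $k_\sigma$ and $k_{\sigma'}$ lies in $K_m$. Thus $m<2a+c_2$. Taking $a=\lfloor(m-c_2)/2\rfloor$, we conclude that $\varrho_m\geq p^a$.
\end{proof}

\begin{proof}[Proof of (2)]
The space $\fh$ is stable under $T$, and it lies in $\fg_{\Qp}$ by Lemma \ref{image}. As $\fh$ is commutative, the nilpotent elements of $\fh\otimes\Cp$ form a subspace defined over $\Qp$. This subspace contains $\Theta_z(\fs)$, so all elements of $\fh$ are nilpotent. By \cite{BT}, some parabolic subgroup of $G_{\Qp}$ contains the normalizer of $\exp\fh$ and has $\exp\fh$ in its unipotent radical $N$. Choose a cocharacter $\nu$ over $\Qp$ that commutes with $T$ and has $\Lie N$ as its part of positive weight.

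\emph{The flow exists over every ball $B\subset\fs$.} Put $g_i=\nu(p)^{-i}$. Since $g_i$ commutes with $E$, the same order of $E\otimes\Qp$ acts on the $p$-divisible groups at all the points $zg_i$. The projector $\varepsilon$ comes from $E\otimes\Qb$, so $\|\varepsilon\|_{zg_i}$ is bounded. By \eqref{equiv}, $\Theta_{zg_i}$ tends to $0$ on $\fs$. Lemma \ref{norms} shows that $\sup_B\|X\|_{zg_i}\to0$. So Proposition \ref{key} applies to $zg_i$ and $B$, with $a\to\infty$ as $i\to\infty$. Translating by $g_i^{-1}$ gives the flow $\Phi$ of $z$ over $B$. Its monodromy satisfies $g_i^{-1}k_\sigma g_i\to1$, so $k_\sigma\in N(\Qp)$.

\emph{The monodromy is equivariant.} Let $\tau\in T(\Qp)$ be so close to $1$ that it preserves $B$ and is an automorphism of the $p$-divisible group at $zg_i$. By Grothendieck--Messing theory, $\tau$ lifts to an isomorphism from the deformation with parameter $X$ to the deformation with parameter $\tau\cdot X$. Since $\tau$ commutes with $g_i$,
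\begin{equation}\label{tequiv}
k_{\tau_*\sigma}=\tau k_\sigma\tau^{-1}.
\end{equation}

\emph{The monodromy equals $\exp\kappa[\Theta_z]$.} Let $\fn\subset\Lie N$ be the Lie algebra generated by the $\log k_\sigma$. It is independent of $B$ when $B$ is large, and it is $T$-stable by \eqref{tequiv}. The map $\sigma\mapsto\log k_\sigma\bmod[\fn,\fn]$ is a homomorphism. By Lemma \ref{kummer}(3), it equals $\kappa[g]$ for a unique entire map
\[
g:\fs\to(\fn/[\fn,\fn])\otimes\Cp.
\]
By \eqref{tequiv} and uniqueness, $g$ is equivariant for an open subgroup of $T(\Qp)$. Such a subgroup is Zariski dense, so each homogeneous part of $g$ is equivariant for $\mu_A$. The part of degree $d$ therefore has values in weight $d$. The weights of $\mu_A$ on $\fg$ are at most $1$, so $g$ is linear.

Let $\ell:\End(L)\to\Zp$ be a linear form that vanishes on $[\fn,\fn]$. By \eqref{logk}, $\kappa[\ell g-\ell\Theta_z]$ is divisible by $p^{2a-1}$ on $\pi_1(B_a)$, for all $a\geq2$. As in Lemma \ref{image}, this forces $\ell g=\ell\Theta_z$ on $\fs$. Hence $\fh\subset\fn$, and
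\[
\log k_\sigma\equiv\kappa[\Theta_z](\sigma)\pmod{[\fn,\fn]}
\]
on every ball. So $\fn=\fh+[\fn,\fn]$. As $\fn$ is nilpotent, it is generated by $\fh$. Therefore $\fn=\fh$ and $k_\sigma=\exp\kappa[\Theta_z](\sigma)$.

\emph{Conclusion.} Let $f\in\cN_m$, and let $B\subset\fs$ be any ball. Choose a lattice $\fh'\subset\fh$ that contains $\fh_m$ and $\kappa[\Theta_z](\pi_1(B))$. The finite group $\fh'/\fh_m$ acts, through $\exp$, on the forms in $\cN_\infty$ fixed by $\exp\fh_m$. So $f$ is a finite sum of forms $f_h$, with $h\in\Hom(\fh_m,\Zp)$ and $\exp(Y)f_h=\psi(h(Y))f_h$ for $Y\in\fh'$. Then $\e(-h\Theta_z)\,f_h\circ\Phi$ is invariant under $\pi_1(B)$, hence analytic on $B$. As $B$ is arbitrary, $\varrho_m=0$.
\end{proof}

\begin{rmk}
Both cases occur at the points of $U(n)\times U(n)\subset U(n,n)$ used in the doubling method \cite[\S10]{Eis}. Let $\mathcal K$ be the imaginary quadratic field, and suppose that $p$ does not split in it. These points are then supersingular. Write $V_{\Qp}=W_1\oplus W_2$ for the two Hermitian spaces over $\mathcal K_p$. The torus $T$ acts on $\fp$ by scalars, so every $\fs$ is $T$-stable.

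Embed $\Hom_{\mathcal K_p}(W_2,W_1)$ in $\fg_{\Qp}$ by $b\mapsto b-b^*$. Over $\Cp$ it is the sum of the subspaces of weights $1$ and $-1$, which correspond to the two embeddings of $\mathcal K_p$. So every $\mathcal K_p$-subspace $\fh$ of it arises from a space $\fs$ of dimension $\dim_{\mathcal K_p}\fh$. For $\fs=\fp$, the space $\fh$ is not commutative. Now let $I_1\subset W_1$ and $I_2\subset W_2$ be totally isotropic of dimension $r$; one can always take $r=\lfloor(n-1)/2\rfloor$. The product of any two elements of $\fh=\Hom(W_2/I_2^\perp,I_1)$ is zero. Thus an $r\times r$ block of the $n\times n$ matrix of operators has $\varrho_m=0$ at these supersingular points, even at level prime to $p$.
\end{rmk}

\section{Other Shimura varieties}\label{other}

In this section we dispense with abelian varieties and with good reduction, at the cost of an inexplicit constant.

Let $(G,\mathcal X)$ be any Shimura datum such that the rational points of the center are discrete in its finite adelic points. Let $V$ be a faithful representation of $G$, and define $L$, $K_m$ and $M_m$ as before. The standard principal bundle has a flat connection and a reduction to the Hodge parabolic, both defined over $\Qb$ \cite{Har,Mil}. Let $\cP_m$ be this reduction, and let $\fp$ be the opposite nilradical, with a norm given by a lattice. The vector fields $\theta_X$, the rings $\cN_m$ and the types are defined as before. The proof of Lemma \ref{compare} is unchanged, and special points have adapted frames over $\Qb$. Forms still separate the points of a fiber, since the canonical bundle is ample.

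The following lemma replaces Proposition \ref{key}.

\begin{lem}\label{newton}
Let $B$ be a ball, regarded as the unit ball of a norm. Let $k:\pi_1(p^8B)\to GL(L)$ be a continuous homomorphism with $k\equiv1\bmod p^8$. Then there is a linear map $\Theta$ with values in $\End(L)\otimes\Cp$, of norm at most $1$, such that for every even $a\geq8$,
\[
k\equiv1+\kappa[\Theta]\pmod{p^{2a-12}}\qquad\text{on }\pi_1(p^aB).
\]
\end{lem}

\begin{proof}
We construct by induction maps $g_a=\Theta_a+f_a$ on $p^aB$ such that $k\equiv1+\kappa[g_a]$ modulo $p^{2a-8}$ on $\pi_1(p^aB)$. Here $\Theta_a$ is linear of norm at most $1$, while $f_a$ vanishes to order $2$ at the origin and has norm at most $p^{10-2a}$ on $p^aB$. Start with $g_8=0$.

Suppose that $g_a$ is given. Its norm on $p^aB$ is at most $p^{-a}$. So $k\equiv1\bmod p^{a-2}$ by Lemma \ref{kummer}(1), and $k-1$ is additive modulo $p^{2a-4}$. By Lemma \ref{kummer}(2),
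\[
k-1-\kappa[g_a]\equiv p^{2a-8}\kappa[l]\pmod{p^{2a-4}},
\]
where each entry of $l$ is the logarithm of a unit on $p^aB$ with value $1$ at $0$. The norm of $l$ on $p^{a+2}B$ is less than $p^{-2}$. Put $g_{a+2}=g_a+p^{2a-8}l$. The correction has norm at most $p^{6-2a}$ on $p^{a+2}B$, and its linear part has operator norm at most $p^{8-a}$. The norm of $f_a$ on $p^{a+2}B$ is at most $p^{-4}p^{10-2a}$. This completes the induction.

The $\Theta_a$ converge to a limit $\Theta$, and $g_a-\Theta$ has norm at most $p^{10-2a}$ on $p^aB$. Apply Lemma \ref{kummer}(1) once more.
\end{proof}

\begin{thm}\label{general}
Let $z$ be any point of $\cP_\infty(\Cp)$. There are an integer $c$ and a linear isomorphism $\Theta_z$ from $\fp$ onto the nilradical of a parabolic subalgebra of $\fg_{\Cp}$, with the following properties. As before, put $\xi_z(X)=\tr(h\Theta_z(X))$.
\begin{enumerate}
\item If $f$ has type $(a,h)$, then \eqref{taylor} equals $\exp(\xi_z(X))F(X)$, where $F$ converges for $\|X\|\leq p^{-a-c}$.
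\item If moreover $P_1,\dots,P_r$ have no zero in the closed ball of radius $p^{a+c}$ about $\xi_z$, then $(n_i)\mapsto\bigl(\prod_iP_i(\xi_z)^{-n_i}P_i(\theta)^{n_i}f\bigr)(z)$ extends to a locally analytic function on $\Zp^r$.
\item Given nonzero $P_1,\dots,P_r$, every $\pi$ as in Theorem \ref{test}(1) contains a nonzero form of a type to which (2) applies.
\end{enumerate}
\end{thm}

\begin{proof}
The formal flow of the commuting vector fields $\theta_X$ on $\cP_0$ converges on a small ball. Shrink the ball until the cover $\cP_8$ splits over it, and apply Lemma \ref{newton}. We obtain $\Theta_z$ and $c$ such that, for every $a$, the monodromy over $B_a=\{\|X\|\leq p^{-a-c}\}$ lies in $K_a$ and satisfies \eqref{mono}. Part (1) follows as in Corollary \ref{expansion}. By Cauchy's inequalities, $P\mapsto P(\theta)f(z)$ then extends to a bounded functional on the analytic functions on the ball of radius $p^{a+c}$ about $\xi_z$. Applying it to $\prod(P_i/P_i(\xi_z))^{x_i}$ gives (2).

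We next show that $\Theta_z$ is, up to sign, the geometric Sen operator at $z$. We recall its definition \cite{Fal,RC1}. Let $x_i$ be linear coordinates on $\fp$. On a small enough ball there are commuting matrices $\Theta'_i$ of analytic functions, and $Z\in GL(L\otimes S[1/p])$ with $Z(\tilde0)=1$, such that
\[
k_\sigma\,\sigma(Z)=Z\exp\Bigl(\sum_i\kappa[x_i](\sigma)\,\Theta_i'\Bigr).
\]
Here $S$ is again the completion of $\bar R$. Up to sign, the Sen operator at $z$ is $\Theta'=\sum x_i\Theta_i'(0)$.

Restrict this identity to $B_a$, and let $a\to\infty$. Then $Z\to1$ uniformly, because $Z$ is a uniform limit of functions on finite covers. Both $k_\sigma-1$ and $\kappa[x_i](\sigma)$ have norm $O(p^{-a})$. By \eqref{mono}, the cocycle
\[
\sigma\longmapsto\kappa[\Theta_z](\sigma)-\sum_i\kappa[x_i](\sigma)\,\Theta_i'(0)+\sigma(Z)-Z
\]
therefore has norm $o(p^{-a})$. On a ball, the Hodge--Tate isomorphism gives a bounded $\Cp$-linear map from continuous $S[1/p]$-valued cocycles to one-forms. It kills coboundaries and sends $\kappa[g]$ to $dg$ (\cite[Proposition 3.23, Lemma 3.24]{Sch2}; for boundedness see \cite[\S5]{Sch1}). Apply this after rescaling $B_a$ to a fixed ball. We find $p^{-a}\|\Theta_z-\Theta'\|=o(p^{-a})$, so $\Theta_z=\Theta'$.

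By \cite[Theorem 5.2.5]{RC2}, the geometric Sen operator of the tower $M_\infty\to M_0$ maps the tangent space isomorphically onto the nilradical of the Hodge--Tate parabolic. The $\theta_X$ identify $\fp$ with this tangent space, which proves the assertion about $\Theta_z$. Finally, the opposite nilradical lies in the closure of the regular nilpotent orbit. So the proofs of Proposition \ref{most}(1) and Theorem \ref{test} apply, with $p^{a+c}$ in place of $p^a$, and give (3).
\end{proof}

\begin{thebibliography}{EFMV18}

\bibitem[AI19]{AI2} F.~Andreatta and A.~Iovita, \emph{Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field}, arXiv:1905.00792.

\bibitem[AI21]{AI1} F.~Andreatta and A.~Iovita, \emph{Triple product $p$-adic $L$-functions associated to finite slope $p$-adic families of modular forms}, Duke Math. J. \textbf{170} (2021).

\bibitem[BT71]{BT} A.~Borel and J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I}, Invent. Math. \textbf{12} (1971).

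\bibitem[dSG17]{dSG} E.~de Shalit and E.~Goren, \emph{Theta operators on unitary Shimura varieties}, arXiv:1712.06969.

\bibitem[EFMV18]{EFMV} E.~Eischen, J.~Fintzen, E.~Mantovan and I.~Varma, \emph{Differential operators and families of automorphic forms on unitary groups of arbitrary signature}, Doc. Math. \textbf{23} (2018).

\bibitem[Eis12]{Eis} E.~Eischen, \emph{$p$-adic differential operators on automorphic forms on unitary groups}, Ann. Inst. Fourier \textbf{62} (2012); arXiv:1006.4898.

\bibitem[EM21]{EM} E.~Eischen and E.~Mantovan, \emph{$p$-adic families of automorphic forms in the $\mu$-ordinary setting}, Amer. J. Math. \textbf{143} (2021).

\bibitem[Fal05]{Fal} G.~Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. \textbf{198} (2005).

\bibitem[Far08]{Far} L.~Fargues, \emph{L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld et applications cohomologiques}, in Progr. Math. \textbf{262}, Birkh\"auser, 2008.

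\bibitem[FW23]{FW} Y.~Fan and X.~Wan, \emph{$p$-adic Waldspurger formula for non-split primes and converse of Gross--Zagier and Kolyvagin theorem}, arXiv:2304.09806.

\bibitem[GHH26]{GHH} A.~Graham, P.~van Hoften and S.~Howe, \emph{$p$-adic Maass--Shimura operators on $\mu$-ordinary Igusa varieties}, arXiv:2607.07427.

\bibitem[GPR23]{GPR} A.~Graham, V.~Pilloni and J.~Rodrigues Jacinto, \emph{$p$-adic interpolation of Gauss--Manin connections on nearly overconvergent modular forms and $p$-adic $L$-functions}, preprint, 2023.

\bibitem[Har86]{Har} M.~Harris, \emph{Arithmetic vector bundles and automorphic forms on Shimura varieties. II}, Compositio Math. \textbf{60} (1986).

\bibitem[Kat78]{Katz} N.~Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. \textbf{49} (1978).

\bibitem[Kis10]{Kis} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{23} (2010).

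\bibitem[Kri18]{Kriz} D.~Kriz, \emph{A new $p$-adic Maass--Shimura operator and supersingular Rankin--Selberg $p$-adic $L$-functions}, arXiv:1805.03605.

\bibitem[LZZ18]{LZZ} Y.~Liu, S.~Zhang and W.~Zhang, \emph{A $p$-adic Waldspurger formula}, Duke Math. J. \textbf{167} (2018).

\bibitem[Mes72]{Mes} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. \textbf{264}, Springer, 1972.

\bibitem[Mil90]{Mil} J.~S.~Milne, \emph{Canonical models of (mixed) Shimura varieties and automorphic vector bundles}, in Automorphic forms, Shimura varieties, and $L$-functions, Vol.~I, Academic Press, 1990.

\bibitem[MM74]{MM} B.~Mazur and W.~Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. \textbf{370}, Springer, 1974.

\bibitem[MW87]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987).

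\bibitem[NV21]{NV} P.~Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem[Pan22]{Pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[PS16]{PS} V.~Pilloni and B.~Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec \textbf{40} (2016).

\bibitem[RC22a]{RC1} J.~E.~Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

\bibitem[RC22b]{RC2} J.~E.~Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[Rod75]{Rod} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, in Lecture Notes in Math. \textbf{466}, Springer, 1975.

\bibitem[Sch13a]{Sch1} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).

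\bibitem[Sch13b]{Sch2} P.~Scholze, \emph{Perfectoid spaces: a survey}, in Current developments in mathematics 2012, International Press, 2013.

\bibitem[Shi00]{Shi} G.~Shimura, \emph{Arithmeticity in the theory of automorphic forms}, Amer. Math. Soc., 2000.

\bibitem[SW13]{SW} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013).

\end{thebibliography}

\end{document}
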